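\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corA}{Corollary A.1}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corB}{Corollary B.1}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\h}{\mathrm h}
\newcommand{\HH}{\mathrm H}
\newcommand{\vv}{\mathsf v}
\newcommand{\ww}{\mathsf w}
\newcommand{\cS}{\mathcal S}
\newcommand{\OS}{\mathcal O_{K,\mathcal S}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
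\newcommand{\bz}{\mathbf z}
\newcommand{\sL}{\mathsf L}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Unbounded noise and polynomial measures]{Transcendence under unbounded noise and polynomial transcendence measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nguyen recently proved that a series $\sum a_i\beta^{-i}$ over a number field $K$ lies in $K$ or is transcendental when its coefficients have long repetitions whose mismatches lie in a bounded number of short intervals. We let the number of intervals tend to infinity, and we let the exponent of the repetitions decrease to its critical value. We also replace the exponent $(2d)^{c(\log 4d)(\log\log 4d)}$ in his transcendence measure by $(2d)^c$, under weaker hypotheses. For very long repetitions, a separate elementary argument allows $o(\log t)$ mismatches in a prefix of length $t$, in every algebraic base and however rare the repetitions are. As an application, the expansion of an algebraic irrational number in an integer base contains $\gg n\log n$ distinct blocks of length $n$ for infinitely many $n$.
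\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A number whose digits repeat early and at length is unusually close to numbers with eventually periodic digits. Roth's method forbids this for an algebraic number outside the field of the base. Ferenczi and Mauduit~\cite{FM} applied this principle to Sturmian expansions. Adamczewski, Bugeaud and Luca~\cite{ABL,AB1} extended it by means of the Subspace Theorem, and in~\cite{AB2} the amount of repetition needed was expressed through the Diophantine exponent $\mathbf{Dio}$. The work of Corvaja and Zannier~\cite{CZ} on lacunary series, followed by~\cite{BDJ,LOW} among others, showed that the repetitions need not be exact. Nguyen~\cite{Ng} brought these results together by introducing the refined Diophantine exponent $\mathbf{Rdio}$.

We work in his setting throughout. Let $K$ be a number field, $\vv$ a place of $K$, and $\beta\in K$ with $|\beta|_\vv>1$. Let $\cS$ be a finite set of places containing the archimedean ones, enlarged so that $\beta$ is an $\cS$-unit. Let $\ba=a_0a_1\cdots$ be a word over $\OS$ with $\h(a_i)=o(i)$. We put
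\[
\xi=\sum_{i\ge0}a_i\beta^{-i}\in K_\vv,\qquad \kappa=\frac{\log|\beta|_\vv}{\log \HH(\beta)}\in(0,1].
\]
Here $\HH$ is the absolute Weil height, $\h=\log\HH$, and absolute values are normalized as in \S\ref{ss:pre}. We have $\kappa=1$ when $\beta$ is an integer, a Pisot number or a Salem number, $K=\mathbb Q(\beta)$, and $\vv$ is the given real place.

\begin{definition}
A \emph{repetition} of $\ba$ is a triple of integers $-1\le r<s<t$, together with $\delta\ge0$ disjoint intervals of integers in $(s,t]$, such that
\[
a_i=a_{i-(s-r)}\quad\text{for all $i\in(s,t]$ outside these intervals.}
\]
The intervals form the \emph{noise}, and $\ell$ denotes their total cardinality. The \emph{margin} is $\epsilon=\kappa-s/t$. Given $\vartheta\in(0,1)$, the repetition is \emph{$\vartheta$-admissible} if $\epsilon>0$ and $\ell\le\vartheta\epsilon t$.
\end{definition}

For a sequence of repetitions we write $r_n,s_n,t_n,\delta_n,\ell_n,\epsilon_n$. In this language, $\mathbf{Rdio}(\ba)$ is the supremum of the $\rho$ such that, for each $\epsilon'>0$, there are repetitions with $t_n\ge\rho s_n$, $s_n-r_n\to\infty$, $\ell_n\le\epsilon'(t_n-s_n)$, and $\delta_n$ \emph{bounded}. Nguyen's main theorem~\cite[Theorem~A]{Ng} says that $\xi$ lies in $K$ or is transcendental if $\mathbf{Rdio}(\ba)>1/\kappa$. It thus requires both $\delta_n$ and $1/\epsilon_n$ to be bounded.

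Our first result removes both requirements. We measure the growth of the coefficients by
\[
\h^*(t)=\log(t+2)+\sup_{i\ge0}\frac{t\,\h(a_i)}{\max\{i,t\}}\qquad(t\geq1).
\]
This function is non-decreasing and is $o(t)$.

\begin{thmA}
Let $\vartheta\in(0,1)$. Suppose that $\ba$ has a sequence of $\vartheta$-admissible repetitions with $t_{n+1}\ge2t_n$ and
\begin{equation}\label{eq:size}
(1+\delta_n)\,\h^*(t_n)=o(\epsilon_nt_n).
\end{equation}
Suppose also that one of the following holds:
\begin{itemize}
\item[(i)] $(1+\delta_n)^7/\epsilon_n=O(n^\gamma)$ for some $\gamma<1$;
\item[(ii)] $\kappa=1$ and $(1+\delta_n)/\epsilon_n=o(n)$.
\end{itemize}
Then $\xi$ lies in $K$ or is transcendental.
\end{thmA}

The case of bounded $\delta_n$ and $1/\epsilon_n$ contains Nguyen's theorem (Proposition~\ref{prop:compare}). Condition~\eqref{eq:size} follows from (i) or (ii) as soon as $\h(a_i)=O(i/\log i)$, and in particular over a finite alphabet. In general its $o$ cannot be replaced by $O$, and the critical value $\kappa$ cannot be improved (Examples~\ref{ex:size} and~\ref{ex:margin}).

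Statements in which the margin tends to $0$ go back to Cugiani and Mahler; see~\cite{Bu}. For exact repetitions in an integer base, the best one we know is due to Stephan~\cite{St2}. He shows that an algebraic irrational has repetitions of margin $\epsilon$ at $O(\epsilon^{-2}\log^2(2/\epsilon))$ dyadic scales. We obtain $O(\epsilon^{-1})$. This has a consequence for the number $p(n,\ba)$ of distinct blocks of length $n$ in $\ba$.

\begin{corA}
Let $\ba$ be the expansion in an integer base $b\ge2$ of a real algebraic number of degree $d\ge2$. Then
\[
\limsup_{n\to\infty}\frac{p(n,\ba)}{n\log n}\ge\frac{c}{\log d},
\]
where $c>0$ depends only on $b$.
\end{corA}

Bugeaud and Evertse~\cite{BE} proved that $p(n,\ba)/(n(\log n)^\eta)$ is unbounded for $\eta<1/11$. Stephan extended this to $\eta<1/4$ in~\cite{St1} and to $\eta<1/2$ in~\cite{St2}.

We turn to transcendence measures. Following Baker~\cite{Ba} and Adamczewski and Bugeaud~\cite{AB3,AB4}, Nguyen considers repetitions which occur at all scales, in the sense of his Condition $(**)_\rho$ with $\rho>1/\kappa$. He proves~\cite[Theorem~B]{Ng} that
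\[
|\xi-\alpha|_\vv\ge\HH(\alpha)^{-(2d)^{c(\log4d)(\log\log4d)}}
\]
for algebraic $\alpha\notin K$ of degree at most $d$ and large height. We make the exponent polynomial in $d$.

\begin{thmB}
Let $\vartheta\in(0,1)$. Suppose that $\ba$ has a sequence of $\vartheta$-admissible repetitions such that $t_n\to\infty$, while $\delta_n$, $1/\epsilon_n$ and $t_{n+1}/t_n$ are bounded. Then there is $c>0$ such that, for every $d\ge1$ and every algebraic $\alpha\notin K$ of degree at most $d$,
\[
|\xi-\alpha|_\vv\ge(2\HH(\alpha))^{-(2d)^c}.
\]
\end{thmB}

The hypothesis follows from $(**)_\rho$. The conditions $r_n\ll s_n-r_n$ and $t_n\ll s_n$, which are part of $(**)_\rho$, are not needed. With Mahler's exponents $\omega_d$ and the classes of $U_m$-numbers defined as in~\cite[\S1]{Ng}, we deduce the following trichotomy.

\begin{corB}
Under the hypotheses of Theorem~B, either $\xi\in K$, or $\xi$ is a ($p$-adic) $U_m$-number with $m\le[K:\mathbb Q]$, or there is $c>0$ such that $\omega_d(\xi)\le(2d)^c$ for all $d\ge1$.
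\end{corB}

Theorems~A and~B come from one bound for the number of scales at which an algebraic number can have a repetition (Proposition~\ref{prop:count}). As in~\cite{CZ,Ng}, each noise interval becomes a new variable. The Quantitative Subspace Theorem~\cite{Ev96,EF} is not strong enough for our purpose: its bounds are exponential in the dimension, at least quadratic in $1/\epsilon$, and contain a factor $\log\log d$. We therefore prove the statement we need, following Schmidt's method in the form given to it by Evertse~\cite{Ev96}. The auxiliary polynomial is of the type used in~\cite{FW,EF}, with weights that vary from block to block as in~\cite{St2}. We make three changes.
\begin{itemize}
\item The exterior power is replaced by a space of matrices with a determinantal hypersurface. This keeps the dimension polynomial.
\item We bound the total weighted degree instead of fixing the degree of each block. This turns $\epsilon^{-2}$ into $\epsilon^{-1}$.
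\item We use a form of Roth's lemma in which the required ratio of the weights does not depend on the number of variables. This removes $\log\log d$.
\end{itemize}

In Theorem~A the noise is limited by the index $n$, so rare repetitions can carry little of it. Our last result has no such restriction. It concerns repetitions of unbounded exponent, and it holds for every $\beta$.

\begin{thmC}
Let $0<\eta<1$ and assume that $\h(a_i)=O(i^{1-\eta})$. Suppose that $\ba$ has a sequence of repetitions with
\[
\frac{t_n}{s_n+1}\to\infty,\qquad\delta_n=o(\log t_n),\qquad\ell_n\le t_n^{1-\eta}.
\]
Then $\xi$ lies in $K$ or is transcendental. In particular, the last two conditions can be met whenever the Hamming distance between $a_{r_n+1}\cdots a_{r_n+t_n-s_n}$ and $a_{s_n+1}\cdots a_{t_n}$ is $o(\log t_n)$.
\end{thmC}

The proof uses one repetition at a time and no form of the Subspace Theorem. It is close in spirit to Mahler's method, although no functional equation is available.

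\begin{remark}
Two natural statements remain unproved. The first is that, over a finite alphabet, one may drop every restriction on $\delta_n$ in Nguyen's theorem. This would imply that the non-zero binary digits of an algebraic irrational have positive lower density, which is far beyond what is known (compare~\cite{BBCP}). Our results stop at $\delta_n=o(\log t_n)$, and we do not claim that the exponent $7$ is optimal. The second is that $\omega_d(\xi)=O(d)$ in the last case of Corollary~B.1. Our bound does not exclude $T$-numbers whose exponents grow polynomially.
\end{remark}

Section~\ref{s:rep} contains elementary estimates and examples. In Section~\ref{s:trans} we establish the counting result and deduce Theorem~A and Corollary~A.1. Section~\ref{s:meas} treats Theorem~B and Corollary~B.1, and Section~\ref{s:C} treats Theorem~C.

\section{Repetitions with noise}\label{s:rep}

\subsection{Basic properties}

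\begin{proposition}\label{prop:compare}
If $\mathbf{Rdio}(\ba)>1/\kappa$, then the hypotheses of Theorem~A hold. If $\ba$ satisfies Condition $(**)_\rho$ of~\cite{Ng} for some $\rho>1/\kappa$, then those of Theorem~B hold.
\end{proposition}

\begin{proof}
In both cases there are $\rho>1/\kappa$ and repetitions with $t_n\to\infty$, $t_n\ge\rho s_n$, $\delta_n$ bounded and $\ell_n\le\frac12(\kappa-1/\rho)t_n$. They are $\frac12$-admissible, with $\epsilon_n\ge\kappa-1/\rho$. For Theorem~A, pass to a subsequence with $t_{n+1}\ge2t_n$ and use $\h^*(t)=o(t)$. For Theorem~B, the boundedness of $t_{n+1}/t_n$ is part of $(**)_\rho$.
\end{proof}

Given a repetition, we call $p=s-r$ its \emph{period} and set $\tilde a_i=a_i-a_{i-p}$, where $a_i=0$ for $i<0$. Then $1\le p\le s+1$,
\[
(1-\beta^{-p})\xi=\sum_{i\ge0}\tilde a_i\beta^{-i},
\]
and $\tilde a_i=0$ for all $i\in(s,t]$ outside the noise.

\begin{lemma}\label{lem:basic}
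For $0\le u^-\le u^+\le t$ and $\ww\in\cS$,
\[
\Bigl|\sum_{u^-\le i\le u^+}\tilde a_i\beta^{-i}\Bigr|_\ww\le e^{3\h^*(t)}\max\bigl\{|\beta|_\ww^{-u^-},|\beta|_\ww^{-u^+}\bigr\}.
\]
If $\h^*(t)\le\frac t2\log|\beta|_\vv$, then $\bigl|\sum_{i>t}\tilde a_i\beta^{-i}\bigr|_\vv\ll e^{\h^*(t)}|\beta|_\vv^{-t}$, with a constant depending only on $|\beta|_\vv$.
\end{lemma}

\begin{proof}
Use the triangle inequality and $\log|a_i|_\ww\le\h(a_i)\le\h^*(t)\max\{1,i/t\}$.
\end{proof}

\subsection{Examples}
In the first two examples, $\frac12<c<1$ and $u_j=\lfloor\exp(j^c)\rfloor$ for $j\ge j_0$, with $j_0$ large. For fixed $\rho>1$, the interval $(t/\rho,t]$ contains $\asymp(\log t)^{1/c-1}$ of the $u_j$.

\begin{example}
Let $\ba$ be the characteristic word of $\{u_j\}$. The differences $u_{j+1}-u_j$ increase strictly, so no block containing two letters $1$ occurs twice. Hence $\mathbf{Dio}(\ba)=1$, and $\mathbf{Rdio}(\ba)=1$ by~\cite[Proposition~2.1]{Ng}. Thus Nguyen's theorem applies to no base. Theorem~C, with period $1$ and $s\sim t/\log\log t$, applies to every base.

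Now let $c>7/8$ and $c'<\kappa$, and overwrite the $\lfloor c'(u_{j+1}-u_j)\rfloor$ letters following each $u_j$ with arbitrary digits $0$ and $1$. The noise may then have positive density. Theorem~A(i) applies, with period $1$, $t_n=2^n$, and $s_n/t_n$ close to a small constant.
\end{example}

\begin{example}\label{ex:size}
Let $\beta=2$ and $m_j=\lfloor2^{u_j}\sqrt2\rfloor$. Put $a_{u_{j_0}}=m_{j_0}$ and $a_{u_j}=m_j-2^{u_j-u_{j-1}}m_{j-1}$ for $j>j_0$, and let all other letters be $0$. Then $\xi=\sqrt2$ and $\h^*(t)\ll t(\log t)^{1-1/c}$. The repetitions of period $1$ with $t_n=2s_n=2^n$ have $\delta_n,\ell_n\ll n^{1/c-1}$. For large $n$ they satisfy all hypotheses of Theorem~A(ii), except that~\eqref{eq:size} holds with $O$ in place of $o$.
\end{example}

\begin{example}\label{ex:margin}
Let $K=\mathbb Q$ and $\beta=3/2$, with the real place, so that $\beta^{1/\kappa}=3$. We build a word over $\{-4,\dots,2\}$ with $\xi=\sqrt2$. Suppose that $a_0,\dots,a_{T-1}$ are chosen and that $y=\beta^T(\sqrt2-\sum_{i<T}a_i\beta^{-i})\in[0,2]$. Given $L$, successive congruences modulo $3$ give
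\[
\lfloor3^Ly\rfloor=\sum_{i=0}^La_{T+i}2^i3^{L-i},\qquad a_{T+1},\dots,a_{T+L}\in\{0,1,2\},\quad a_T\in\mathbb Z,
\]
and then $-4\le a_T\le2$. The remaining error in $y$ lies in $[0,3^{-L})$. We may therefore append zeros and start again at $T'=T+\lfloor L/\kappa\rfloor$. If $L$ grows quickly, the runs of zeros are noiseless repetitions whose margins tend to $0$ as fast as we please.
\end{example}

\section{Transcendence result}\label{s:trans}

\subsection{Diophantine prerequisites}\label{ss:pre}

For a place $\ww$ of $K$, we take $|\cdot|_\ww$ to be the standard absolute value raised to the power $[K_\ww:\mathbb Q_\ww]/[K:\mathbb Q]$. The triangle inequality and the product formula hold. For a vector or a polynomial, $|\cdot|_\ww$ is the maximum over the coefficients and $\HH=\prod_\ww|\cdot|_\ww$. The height of a number or of a matrix is that of the vector formed by $1$ and its entries. We fix an embedding of $\Qbar$ over $K$ in an algebraic closure of $K_\vv$, and we write
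\[
q=\HH(\beta),\qquad\text{so that}\quad|\beta|_\vv=q^\kappa .
\]
Liouville's inequality reads $\HH(x)^{-d}\le|x|_\vv\le\HH(x)^d$ for $x\ne0$ with $[K(x):K]\le d$. We use three further known results.

\begin{lemma}[Siegel's lemma; {\cite{BV}, \cite[Theorem~2.9.19]{BG}}]\label{lem:siegel}
Let $[F:K]\le d$. A system of $E$ homogeneous linear equations over $F$ in $V\ge2dE$ unknowns, each of logarithmic height at most $h$, has a non-zero solution in $K^V$ of logarithmic height at most $h+\log V+O_K(1)$.
\end{lemma}

\begin{lemma}[Minkowski's theorem]\label{lem:mink}
For $\ww\in\cS$, let $\sL_\ww\in\mathrm{SL}_\nu(K_\ww)$ and $\rho_{\ww,1},\dots,\rho_{\ww,\nu}>0$. Put $\|\by\|_\ww=\max_j|(\sL_\ww\by)_j|_\ww/\rho_{\ww,j}$. The successive minima $\lambda_1,\dots,\lambda_\nu$ of $\prod_{\ww\in\cS}\|\cdot\|_\ww$ on $\OS^\nu$, with respect to linear independence over $K$, satisfy
\[
\lambda_1\cdots\lambda_\nu\prod_{\ww,j}\rho_{\ww,j}=\exp(O_{K,\cS}(\nu^2)).
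\]
\end{lemma}

The upper bound is the adelic form of Minkowski's second theorem~\cite[Theorem~3]{BV}. The lower bound is the product formula applied to the determinant of vectors realizing the minima.

For a polynomial $f$ over $\Qbar$, let $\h_1(f)$ be its logarithmic height computed with the sum of the moduli of the coefficients at each complex embedding.

\begin{lemma}[Mart\'inez and Sombra~\cite{MS}]\label{lem:MS}
Let $f_1,\dots,f_k\in\Qbar[X_1,\dots,X_k]$ have their exponents in the simplex $\sum_l n_lt_l\le D$, where $t_l>0$. If $\by\in(\Qbar^\times)^k$ is an isolated common zero of multiplicity $\mu$, then for each $i$
\[
\mu\,\h(y_i)\le\Bigl(\prod_{l\ne i}\frac D{t_l}\Bigr)\sum_{j=1}^k\h_1(f_j).
\]
\end{lemma}

This is the inequality displayed after Theorem~1.1 of~\cite{MS}, for the canonical height on the $i$-th factor of $(\mathbb P^1)^k$. The product over $l\neq i$ is the mixed volume of the $i$-th unit segment and $k-1$ copies of the simplex.

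\subsection{A form of Roth's lemma}

Fix positive integers $t_1,\dots,t_m$ and write $\bn\cdot\mathbf t=\sum n_it_i$. The \emph{weighted degree} of a polynomial $P$ is the largest $\bn\cdot\mathbf t$ among its monomials $X^{\bn}$. Its \emph{weighted order} $\ord_{\bx}P$ is the least $\bn\cdot\mathbf t$ with $\partial^{\bn}P(\bx)\ne0$, where $\partial^{\bn}$ denotes the divided derivative.

\begin{proposition}\label{prop:roth}
Let $0<\theta\le1$ and assume that $t_{i+1}\ge3t_i/\theta$ for all $i$. Let $P\in\Qbar[X_1,\dots,X_m]$ be non-zero of weighted degree at most $D$, where $D>0$. If $\bx\in\Qbar^m$ and $\ord_\bx P\ge\theta D$, then for some $i$
\[
\frac D{t_i}\,\h(x_i)\le\Bigl(\frac8\theta\Bigr)^m\Bigl(\h(P)+\frac{3D}{t_1}\Bigr).
\]
\end{proposition}

In Evertse's version of Roth's lemma~\cite{Ev95}, the required ratio and the base of the exponential both carry an extra factor of order $m$. Like his proof, ours follows Faltings' product theorem~\cite{Fa}.

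\begin{proof}
\emph{Choice of a subvariety.} For an integer $\sigma\ge0$, let $V_\sigma\subset\mathbb A^m$ be the set of common zeros of the $\partial^\bn P$ with $\bn\cdot\mathbf t\le\sigma$. For $1\le j\le m+1$, let $\tau_j$ be the least $\sigma$ such that $V_\sigma$ has no component through $\bx$ of codimension less than $j$. Then $0=\tau_1\le\dots\le\tau_{m+1}=\ord_\bx P$.

Choose $k\in\{0,\dots,m\}$ maximizing $\tau_{k+1}-k\theta D/(2m)$. This quantity is $0$ for $k=0$ and at least $\theta D/2$ for $k=m$. Hence $k\ge1$ and
\begin{equation}\label{eq:tau}
\tau_{k+1}\ge\frac{\theta D}2,\qquad\sigma_j:=\tau_{k+1}-\tau_j\ge(k+1-j)\frac{\theta D}{2m}\quad(1\le j\le k).
\end{equation}
As $\tau_k\le\tau_{k+1}-1$, the set $V_{\tau_{k+1}-1}$ has a component $Z\ni\bx$ of codimension exactly $k$. At each point of $Z$, the order of $P$ is at least $\tau_{k+1}$.

\emph{Some coordinate is constant on $Z$.} Suppose not. Then $Z(\mathbb C)$ contains an analytic arc $\by(s)$ with $y_j'(0)\ne0$ for all $j$. Near $\by(0)$, use the coordinates $s_j=y_j^{-1}(X_j)$. Changing each coordinate separately does not affect weighted orders, so
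\[
P=\sum_{\bn}c_\bn(s_m)\prod_{j<m}(s_j-s_m)^{n_j},\qquad c_\bn=0\ \text{ if }\sum_{j<m}n_jt_j<\tau_{k+1}.
\]
For $j\ge2$ put $u_j=X_j-y_j(s_{j-1})$. This is a unit times $s_j-s_{j-1}$, and $X_1,u_2,\dots,u_m$ are local coordinates. Give $u_j$ the weight $t_{j-1}$ and $X_1$ the weight $0$. Then $s_j-s_m$ has order at least $t_j$, so $P$ has order at least $\tau_{k+1}$.

Let $X^\bn$ be the largest monomial of $P$ for the lexicographic order with $X_m>\dots>X_1$. The functions $X_1,\dots,X_{m-1}$ and $X_m-u_m$ do not involve $u_m$. So the coefficient of $u_m^{n_m}$ in $P$ equals that of $X_m^{n_m}$. By induction, the coefficient of $u_2^{n_2}\cdots u_m^{n_m}$ is a non-zero polynomial in $X_1$. Therefore $\tau_{k+1}\le\sum_{j\ge2}n_jt_{j-1}\le\theta D/3$, contrary to~\eqref{eq:tau}. Thus $X_i=x_i$ on $Z$ for some $i$. We may assume that $x_i\ne0$.

\emph{The height of $x_i$.} For $j=1,\dots,k$ we choose
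\[
f_j=\sum_{\bn\cdot\mathbf t\le\tau_j}\zeta_{j,\bn}\,\partial^\bn P,
\]
with roots of unity $\zeta_{j,\bn}$, so that all components of $\{f_1=\dots=f_j=0\}$ through $\bx$ have codimension $j$. This is possible, because no component obtained at the previous step lies in $V_{\tau_j}$ and tuples of roots of unity are Zariski dense. Each $f_j$ has order at least $\sigma_j>0$ along $Z$. Hence $Z$ is a component of $\{f_1=\dots=f_k=0\}$.

Choose a set $I$ of $k$ indices such that $Z$ projects dominantly to the other coordinates. Then $i\in I$. Specialize the other coordinates to sufficiently general roots of unity. The $f_j$ become polynomials in $(X_l)_{l\in I}$ with an isolated common zero $\by$ coming from $Z$, so that $y_i=x_i$ and $\ord_\by f_j\ge\sigma_j$. Let $\mu$ be its multiplicity. The substitution $X_l=y_l+T_l^{t_l}$ multiplies $\mu$ by $\prod_{l\in I}t_l$ and turns weighted orders into ordinary ones. An intersection multiplicity is at least the product of the orders, so
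\[
\mu\prod_{l\in I}t_l\ge\sigma_1\cdots\sigma_k\ge k!\Bigl(\frac{\theta D}{2m}\Bigr)^k\ge\Bigl(\frac\theta{2e}\Bigr)^mD^k.
\]
Translate by $1$ those variables for which $y_l=0$. The polynomial $P$ has at most $\exp(3D/2t_1)$ monomials. The summation of derivatives and the translation each multiply the sum of the moduli of the coefficients by at most $2^{D/t_1}$. Hence $\h_1(f_j)\le\h(P)+3D/t_1$. Lemma~\ref{lem:MS} now gives the result, since $m(2e)^m\le8^m$.
\end{proof}

\subsection{A quantitative subspace statement}

Fix $\Gamma\ge1$. Let $F$ be a field with $K\subset F\subset K_\vv$ and $[F:K]\le d$.

\begin{definition}
A \emph{system} of dimension $\nu\ge2$ and scale $t\in\mathbb Z_{>0}$ consists of a matrix $\sL\in\mathrm{SL}_\nu(F)$, real numbers $0\le u_j^-\le u_j^+\le t$ and $|b_j|\le2t$ for $1\le j\le\nu$, and a non-zero point $\bx\in\OS^\nu$, such that
\[
|(\sL\bx)_j|_\vv\le q^{-b_j},\qquad|x_j|_\ww\le\rho_{\ww,j}:=\max\bigl\{|\beta|_\ww^{-u_j^-},|\beta|_\ww^{-u_j^+}\bigr\}\quad(\ww\in\cS\setminus\{\vv\}).
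\]
Put $c_j=u_j^+-(1-\kappa)u_j^-$, so that $\prod_{\ww\ne\vv}\rho_{\ww,j}=q^{c_j}$, and put $G=\sum_j(b_j-c_j)$. The system has \emph{type} $(\epsilon,\eta)$ if
\[
G\ge\epsilon t,\qquad\sum_j|b_j-c_j|\le\Gamma G,\qquad\max\{1,\h(\sL)\}\le\eta t.
\]
\end{definition}

\begin{proposition}\label{prop:sub}
There is $C$, depending only on $K,\cS,\vv,\beta,\Gamma$, with the following property. Let $N\ge2$, $0<\epsilon\le1$,
\[
\Lambda\ge C\,\frac{N^7\log N}{\epsilon}\,\log\Bigl(2d+\frac{(1-\kappa)N}\epsilon\Bigr),\qquad0<\eta\le e^{-\Lambda}.
\]
Consider at least $\Lambda$ systems of type $(\epsilon,\eta)$ and dimension at most $N$, each scale being at least twice the preceding one. Then for one of them, $\bx$ lies in a hyperplane of $K^\nu$ of logarithmic height at most $e^\Lambda\eta t$.
\end{proposition}

\begin{proof}
Implied constants depend only on $K,\cS,\vv,\beta,\Gamma$, and $C$ is chosen last. Since $t\ge1/\eta\ge e^\Lambda$, any fixed power of $dN\Lambda/\epsilon$ is negligible compared with $t$ and with $1/\eta$. The first three steps concern one system.

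\smallskip\noindent\emph{Step 1: a gap between successive minima.}
Apply Lemma~\ref{lem:mink} with $\sL_\vv=\sL$, $\rho_{\vv,j}=q^{-b_j}$, and the identity matrix at the other places. Write the minima as $q^{\mu_1}\le\dots\le q^{\mu_\nu}$, attained at independent vectors $\by_1,\dots,\by_\nu$. The point $\bx$ shows that $\mu_1\le0$, and the lemma gives
\begin{equation}\label{eq:summu}
\textstyle\sum_j\mu_j=G+O(N^2).
\end{equation}
In particular, $G\le2N\mu_\nu$ and $\sum|\mu_j|\le2N\mu_\nu$. By Liouville's inequality, the entries of $\sL^{\pm1}$ are at most $e^t$ at $\vv$. So $\prod_{\ww\in\cS}\|\by\|_\ww=e^{O(t)}\prod_{\ww\in\cS}|\by|_\ww$, and $|\mu_j|\ll t$.

There is $k$ with $1\le k<\nu$ and $\mu_{k+1}-\max\{\mu_k,0\}\ge\mu_\nu/N$. Then $\bx$ lies in the span $T$ of $\by_1,\dots,\by_k$. Choose $g\in(\mu_\nu/2N,\mu_\nu/N]$ such that $\gamma=g/t$ is an integral power of $2$. We have
\begin{equation}\label{eq:g}
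\frac\epsilon{4N^2}\le\gamma\ll1,\qquad\sum_j|b_j-\mu_j-c_j|\ll N^2g.
\end{equation}

\smallskip\noindent\emph{Step 2: an adapted basis.}
This is Evertse's form of Davenport's lemma~\cite{Ev96}. After multiplication by $\cS$-units, $\|\by_j\|_\ww\ll1$ for $\ww\in\cS\setminus\{\vv\}$ and $\|\by_j\|_\vv\ll q^{\mu_j}$. We perform Gaussian elimination over $K_\vv$. At stage $l$, we renumber the coordinates, together with the rows of $\sL$, so that $\|\cdot\|_\vv$ of the current $l$-th vector is attained at row $l$. We then clear that row from the later vectors, which at most doubles their norms. The result is a family $\by_l'\in\by_l+\sum_{i<l}K_\vv\by_i$ with
\[
(\sL\by_l')_j=0\quad(j<l),\qquad\|\by_l'\|_\vv\le q^{\mu_l+O(N)}.
\]
Now $\OS$ is cocompact in $\prod_{\ww\in\cS}K_\ww$. Adding suitable $\OS$-multiples of $\by_{l-1},\dots,\by_1$ to $\by_l$, in this order, we obtain a vector $\bz_l$ with bounded coordinates in the basis $\by_1',\dots,\by_l'$ at $\vv$, and in the basis $\by_1,\dots,\by_l$ at the other places of $\cS$.

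Let $R=C_1N^4$, where $C_1$ is a large integer constant. Let $\mathsf Z$ be the matrix with columns $\beta^{-Rt}\bz_l$, and put
\[
A_j=c_j+\kappa Rt,\qquad B_j=b_j-\mu_j+\kappa Rt.
\]
The matrix $\mathsf Z$ has entries in $\OS$, it is invertible over $K$, and its first $k$ columns span $T$. For $\ww\in\cS\setminus\{\vv\}$ we have
\begin{equation}\label{eq:Z}
|\mathsf Z_{jl}|_\ww\le e^{O(N)}|\beta|_\ww^{-Rt}\rho_{\ww,j},\qquad
|(\sL\mathsf Z)_{jl}|_\vv\le e^{O(N)}q^{-B_j-\max\{\mu_j-\mu_l,0\}}.
\end{equation}

\smallskip\noindent\emph{Step 3: a volume inequality.}
Put $k'=\nu-k$ and $B=\sum_{j>k}B_j$, so that $g\le B\le2NRt$. Since $c_j$ and $b_j-\mu_j$ are $O(t)$,
\[
\log\frac{A_j}{B_j}=\frac{c_j-b_j+\mu_j}{\kappa Rt}+O\Bigl(\frac{|c_j-b_j+\mu_j|}{R^2t}\Bigr).
\]
By~\eqref{eq:summu} and~\eqref{eq:g}, $k'\sum_j\log(A_j/B_j)=O(N^3/(Rt)+N^3\gamma/R^2)$. This is at most $\gamma/(8NR)$ if $C_1$ and $C$ are large. On the other hand, $\log(1+g/B)\ge\gamma/(4NR)$. Therefore
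\begin{equation}\label{eq:vol}
\frac B{B+g}\prod_j\Bigl(\frac{A_j}{B_j}\Bigr)^{k'}\le\exp\Bigl(-\frac\gamma{8NR}\Bigr).
\end{equation}

\smallskip\noindent\emph{Step 4: selection of the systems.}
Put $\theta=\kappa/(64N^3)$ and, with $C_2$ a large constant,
\[
m(\gamma)=\bigl\lceil C_2N^5\gamma^{-1}\log\bigl(2d+(1-\kappa)N/\epsilon\bigr)\bigr\rceil.
\]
The sum of $m(\gamma)\lceil\log_2(8/\theta)\rceil$ over the powers of $2$ allowed by~\eqref{eq:g} is less than $\Lambda/2$. So we can select $m=m(\gamma)$ systems with the same $\gamma$ and with scales satisfying $t_{i+1}\ge3t_i/\theta$. Also $(8/\theta)^m\le e^{\Lambda/2}$. From now on an index $i$ refers to the $i$-th selected system. We put
\[
\omega=\frac\gamma{16N^3R},
\]
and we let $D$ be large in terms of all the preceding data. Errors will be measured by $E=dmN^2\eta D$, which is negligible compared with $\omega D$.

\smallskip\noindent\emph{Step 5: the auxiliary polynomial.}
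Let $X=(X_1,\dots,X_m)$, where $X_i$ is a $\nu_i\times k_i'$ matrix of variables. There are $M\le mN^2$ variables. To a variable in row $j$ of $X_i$ we give the lower weight $u_{ij}^-+Rt_i$, the upper weight $u_{ij}^++Rt_i$, and the $A$-weight $A_{ij}$. For every monomial,
\[
A\text{-weight}=\text{upper weight}-(1-\kappa)\cdot\text{lower weight}\ \ge\ \kappa\cdot\text{lower weight}.
\]
The number of monomials of $A$-weight at most $D$ is asymptotic to $D^M/(M!\prod_{i,j}A_{ij}^{k_i'})$. Sort them according to the interval of length $\omega D/4$ containing $(1-\kappa)$ times their lower weight. There are at most $1+4(1-\kappa)/(\kappa\omega)$ classes. Let $\mathcal M$ be a largest one. Then
\begin{equation}\label{eq:M}
\max_{\mathcal M}(\text{upper weight})-(1-\kappa)\min_{\mathcal M}(\text{lower weight})\le D+\omega D/4.
\end{equation}
Moreover, every monomial in $\mathcal M$ satisfies $\sum_it_i\deg_{X_i}\le D':=D/(\kappa R)\le D$.

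Let $Y$ be another family of matrices of the same shapes. Let $\Delta_i(Y)$ be the determinant of the square block formed by the last $k_i'$ rows of $Y_i$. For a monomial $Y^\bn$, let $l_i(\bn)$ be the least exponent of a diagonal entry of this block. Define $\Phi_\bn(Y)$ by replacing, for each $i$, the $l_i(\bn)$-th power of the product of these diagonal entries by $\Delta_i(Y)^{l_i(\bn)}$. We use three properties.
\begin{itemize}
\item[(a)] The $\Phi_\bn$ form a basis of $\mathbb Z[Y]$. Indeed, $\Phi_\bn-Y^\bn$ involves only monomials of the same degree with fewer diagonal factors.
\item[(b)] The expansion of a monomial of degree $n$ has coefficients whose moduli sum to at most $(N!)^n$. Indeed, rewriting a diagonal product as $\Delta_i$ plus the remaining terms creates at most $N!$ terms, each with fewer diagonal factors.
\item[(c)] A multiple of $\Delta_i^l$ involves only $\Phi_\bn$ with $l_i(\bn)\ge l$, since multiplication by $\Delta_i$ sends basis elements to basis elements and raises $l_i$ by one.
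\end{itemize}
Give a variable in row $j$ of $Y_i$ the $B$-weight $B_{ij}$. Let $w(\bn)$ be the $B$-weight of $Y^\bn$ plus $\sum_ig_il_i(\bn)$. The function $w$ is homogeneous of degree $1$ on $\mathbb R_{\ge0}^M$. So the region $w\le1$ has volume
\[
\frac1{M!}\int_{\mathbb R_{\ge0}^M}e^{-w}=\frac1{M!}\prod_i\Bigl(\frac{B_i}{B_i+g_i}\prod_jB_{ij}^{-k_i'}\Bigr),\qquad B_i=\sum_{j>k_i}B_{ij}.
\]
Here we used that the minimum of independent exponential variables with rates $B_{ij}$, $j>k_i$, is exponential with rate $B_i$. By~\eqref{eq:vol}, the number of $\bn$ with $w(\bn)<(1+\omega)D$, divided by $|\mathcal M|$, is at most
\[
2\Bigl(1+\frac{4(1-\kappa)}{\kappa\omega}\Bigr)\exp\Bigl(M\omega-\frac{m\gamma}{8NR}\Bigr).
\]
As $M\omega\le m\gamma/(16NR)$ and $1/\omega\ll N^9/\epsilon$, this is at most $1/(2d)$ when $C_2$ is large.

Put $Y_i=\sL_iX_i$. We seek a non-zero $K$-linear combination $P$ of the monomials in $\mathcal M$ such that
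\begin{equation}\label{eq:P}
P=\sum_{w(\bn)\ge(1+\omega)D}p_\bn\Phi_\bn(Y).
\end{equation}
We have $\h(\sL_i^{-1})\ll N^2\eta t_i$, and the degree in $X_i$ is at most $D/t_i$. By (b), the equations to be solved have logarithmic height $O(mN^2\eta D)$. Lemma~\ref{lem:siegel} provides $P$ with $\h(P)\ll E$. By (b) and Liouville's inequality, $|p_\bn|_\vv\le|P|_\vv e^{O(E)}$.

\smallskip\noindent\emph{Step 6: vanishing.}
Substitute $X_i=\mathsf Z_iU_i$ and write $P=\sum_{\bn'}\pi_{\bn'}\Phi_{\bn'}(U)$ with $\pi_{\bn'}\in K$. We claim that
\begin{equation}\label{eq:van}
\pi_{\bn'}=0\qquad\text{whenever}\qquad\textstyle\sum_ig_il_i(\bn')\le\omega D/4.
\end{equation}
The total degree of $P$ is at most $D/t_1\le\eta D$, so factors $e^{O(N^2)}$ per unit of degree contribute $e^{O(E)}$ in all. Outside $\cS$ we have $|\pi_{\bn'}|_\ww\le|P|_\ww$. By~\eqref{eq:Z}, \eqref{eq:M} and (b),
\[
\prod_{\ww\in\cS\setminus\{\vv\}}|\pi_{\bn'}|_\ww\le e^{O(E)}q^{D+\omega D/4}\prod_{\ww\in\cS\setminus\{\vv\}}|P|_\ww.
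\]
At $\vv$ we use~\eqref{eq:P} with $Y_i=\sL_i\mathsf Z_iU_i$. By~\eqref{eq:Z}, an entry in row $j$ of $Y_i$ is a linear form in $U_i$ with coefficients at most $e^{O(N)}q^{-B_{ij}}$. For $l\le k_i<j$ we have $\mu_{ij}-\mu_{il}\ge g_i$. So the Cauchy--Binet formula gives
\[
\Delta_i(Y)=\psi_i\Delta_i(U)+\Psi_i(U),\qquad|\psi_i|_\vv\le e^{O(N^2)}q^{-B_i},\quad|\Psi_i|_\vv\le e^{O(N^2)}q^{-B_i-g_i}.
\]
Expand the powers of $\Delta_i(Y)$ in $\Phi_\bn(Y)$ accordingly. By (c), only terms with at most $l_i(\bn')$ factors $\psi_i\Delta_i(U)$, for each $i$, contribute to $\pi_{\bn'}$. Hence
\[
|\pi_{\bn'}|_\vv\le e^{O(E)}|P|_\vv\,q^{-(1+\omega)D+\omega D/4}.
\]
The product of all these bounds is $e^{O(E)}q^{-\omega D/2}<1$. The product formula proves~\eqref{eq:van}.

Let $\Xi_i$ be any $k_i'\times\nu_i$ matrix over $K$ with kernel $T_i$. The last $k_i'$ rows of $\mathsf Z_i^{-1}$ also have kernel $T_i$. So $\Delta_i(U)$ is a non-zero constant times $Q_i=\det(\Xi_iX_i)$. Since $g_i=\gamma t_i$ and $\omega D/(4\gamma)=\theta D'$, we conclude that $P$ lies in the ideal
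\[
I(Q_1,\dots,Q_m)=\Bigl(\prod_iQ_i^{l_i}\ :\ \sum_il_it_i>\theta D'\Bigr).
\]

\smallskip\noindent\emph{Step 7: restriction to lines.}
After a permutation of the coordinates, we may take $\Xi_i$ to have the identity as its first $k_i'$ columns. Among the other entries of its first row, let $\lambda_i$, in column $j_i$, have the largest height. This row defines a hyperplane containing $\bx_i$, of logarithmic height at most $N\h(\lambda_i)$.

We specialize $X_i$ as follows. The entry $(1,1)$ remains a variable $W_i$. The entries $(j_i,1)$ and $(j,j)$, for $2\le j\le k_i'$, become $1$. All others become $0$. Then $Q_i$ becomes $W_i+\lambda_i$.

We carry this out one variable at a time. Before setting a variable $V$ equal to $c\in\{0,1\}$, we divide $P$ by the largest possible power of $V-c$. This keeps $P$ in the current ideal $I$. Indeed, the current $Q_i$ are non-constant polynomials in disjoint sets of variables. So the quotient by $I$ has a finite filtration whose pieces are isomorphic to $\bigotimes_iK[X_i]/(Q_i)$. As $V-c$ divides no $Q_i$, it is not a zero divisor on these pieces.

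We end with a non-zero polynomial in $W_1,\dots,W_m$, of weighted degree at most $D'$ and weighted order at least $\theta D'$ at $(-\lambda_1,\dots,-\lambda_m)$. Its coefficients are Taylor coefficients of $P$ at a point with coordinates in $\{0,1\}$, so its logarithmic height is $O(E)$. By Proposition~\ref{prop:roth}, some $i$ satisfies
\[
N\h(\lambda_i)\ll(8/\theta)^mRdmN^3\eta t_i.
\]
This gives $N\h(\lambda_i)\le e^\Lambda\eta t_i$, as required.
\end{proof}

\subsection{Counting repetitions}

\begin{proposition}\label{prop:count}
There are $c_0,C_0>0$, depending only on $K,\cS,\vv,\beta,\vartheta$, with the following property. Let $\alpha\in K_\vv\setminus K$ be algebraic with $[K(\alpha):K]\le d$. Consider a family of $\vartheta$-admissible repetitions, each $t$ being at least twice the preceding one, and all satisfying
\begin{equation}\label{eq:hyp}
(1+\delta)\h^*(t)\le c_0\epsilon t,\qquad\h(\alpha)\le t,\qquad|\xi-\alpha|_\vv\le|\beta|_\vv^{-t}.
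\end{equation}
If $\delta+3\le N$ and $\epsilon\ge\epsilon_0$ for all of them, where $0<\epsilon_0\le1$, then their number is at most
\[
C_0\,\frac{N^7\log N}{\epsilon_0}\,\log\Bigl(2d+\frac{(1-\kappa)N}{\epsilon_0}\Bigr).
\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be the last expression, with a large constant in place of $C_0$. We discard the first $O(\Lambda)$ repetitions, so that $t\ge e^{5\Lambda}(1+\h(\alpha))$ for the others. As in~\cite{St1}, we treat short and long periods separately. A repetition is \emph{short} if $p\,\h(\beta)\le\frac12e^{-2\Lambda}t$, and \emph{long} otherwise. We put $\eta=e^{-2\Lambda}$ in the first case and $\eta=e^{-4\Lambda}$ in the second. It suffices to show that there are fewer than $\Lambda$ repetitions of each kind.

\smallskip\noindent\emph{The system attached to a repetition.}
Write $\h^*=\h^*(t)$ and
\[
\sigma=\frac{(1-\vartheta)\epsilon t}{8(1+\delta)}.
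\]
Then $\sigma\ge t/\Lambda$, and $\h^*/\sigma$ is as small as we wish if $c_0$ is small. Start from $[0,s+1]$ and the noise intervals. Whenever two consecutive intervals are at distance less than $\sigma$, replace them by their convex hull. We obtain intervals $J_j=[u_j^-,u_j^+]\subset[0,t]$, $j\ge0$, with $u_0^-=0$ and
\[
u_{j+1}^--u_j^+\ge\sigma,\qquad\sum_j(u_j^+-u_j^-)\le s+1+\ell+\delta\sigma.
\]
Put $x_j=\sum_{i\in J_j}\tilde a_i\beta^{-i}$, and delete the indices $j\ge1$ with $x_j=0$. Lemma~\ref{lem:basic} and~\eqref{eq:hyp} give
\begin{align}
\Bigl|\sum_jx_j-(1-\beta^{-p})\alpha\Bigr|_\vv&\le e^{O(\h^*)}q^{-\kappa t},\label{eq:form}\\
|x_0-(1-\beta^{-p})\alpha|_\vv&\le q^{-\kappa\sigma/2}.\label{eq:head}
\end{align}

In the long case we take the point $(1,\beta^{-p},x_0,x_1,\dots)$, with the intervals $[0,0]$, $[p,p]$, $J_0,J_1,\dots$. In the short case we omit the second coordinate. The matrix $\sL$ is the identity, except that the row of $x_0$ is the linear form in~\eqref{eq:form}. In the short case, the coefficient of the first coordinate in this form is $-(1-\beta^{-p})\alpha$. In both cases $\max\{1,\h(\sL)\}\le\eta t$.

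Multiply the point by an $\cS$-unit which is at most $e^{-3\h^*}$ at each $\ww\in\cS\setminus\{\vv\}$ and is $e^{O(\h^*)}$ at $\vv$. By Lemma~\ref{lem:basic} we obtain a system over $K(\alpha)$. For a suitable constant $C'$, it has $b=\kappa t-C'\h^*$ at $x_0$, and $b=\kappa u^--C'\h^*$ at every other coordinate. So $b-c$ equals $\kappa t-u_0^+-C'\h^*$ at $x_0$, and $-(u^+-u^-)-C'\h^*$ elsewhere. Hence
\[
G\ge\epsilon t-1-\ell-\delta\sigma-(\delta+3)C'\h^*\ge\tfrac12(1-\vartheta)\epsilon t.
\]
Only one difference $b-c$ is positive, and it is at most $\epsilon t$. Thus $\sum|b-c|\le2\epsilon t$. The system has type $(\frac12(1-\vartheta)\epsilon_0,\eta)$, with $\Gamma=4/(1-\vartheta)$.

\smallskip\noindent\emph{There is no relation of small height.}
Suppose that there are at least $\Lambda$ repetitions of one kind. By Proposition~\ref{prop:sub}, one of them satisfies a relation
\[
y'+y''\beta^{-p}+\sum_{j\ge0}y_jx_j=0,\qquad\h(\by)\le e^\Lambda\eta t\le e^{-\Lambda}t,
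\]
with coefficients in $K$, one of which is $1$. Here $y''=0$ in the short case.

We split the relation at the gaps, as in Lenstra's lemma~\cite{Le}. Consider
\[
y'+y''\beta^{-p}+\sum_{i\le j}y_ix_i=-\sum_{i>j}y_ix_i.
\]
If $\ww\in\cS$ and $|\beta|_\ww\le1$, the left side is at most $|\by|_\ww e^{O(\h^*)}|\beta|_\ww^{-u_j^+}$, since $p\le u_0^+$. If $|\beta|_\ww>1$, the right side is at most $|\by|_\ww e^{O(\h^*)}|\beta|_\ww^{-u_j^+-\sigma}$. Outside $\cS$, both sides are at most $|\by|_\ww$. The product of these bounds is $\HH(\by)e^{O(\h^*)}q^{-\sigma}<1$. So both sides vanish for every $j$. It follows that $y_j=0$ for $j\ge1$, and that $y'+y''\beta^{-p}+y_0x_0=0$.

In the short case, \eqref{eq:head} gives
\[
|y'+y_0(1-\beta^{-p})\alpha|_\vv\le\HH(\by)q^{-\kappa t/(2\Lambda)},
\]
and the number on the left has logarithmic height $O(e^{-\Lambda}t)$. In the long case it gives
\[
|y'+y_0\alpha|_\vv\le\HH(\by)\bigl(q^{-\kappa t/(2\Lambda)}+2\HH(\alpha)^dq^{-\kappa p}\bigr),\qquad p\gg e^{-2\Lambda}t,
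\]
while $\by$ and the number on the left have logarithmic height $O(e^{-3\Lambda}t)$. As $d\le e^{\Lambda/2}$, Liouville's inequality forces that number to be zero in either case. Since $\alpha\notin K$, we get $y'=y_0=0$, and then $y''=0$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:pisot}
Let $\kappa=1$, let $\xi$ be algebraic of degree $d\ge2$ over $K$, and let $0<\epsilon\le1$. Consider positive integers $t$, each at least twice the preceding one, such that $a_0\cdots a_t$ contains two occurrences of a word of length at least $\max\{\epsilon t,\h^*(t)/c_0,\h(\xi)\}$. Their number is $O(\epsilon^{-1}\log d)$. Here $c_0$ is taken for $\vartheta=\frac12$, and the implied constant depends only on $K,\cS,\vv,\beta$.
\end{lemma}

\begin{proof}
The two occurrences form a noiseless repetition $(r,s,t')$ with $t'\le t$, where $t'-s$ is the length of the word. It satisfies~\eqref{eq:hyp} with $\alpha=\xi$. Group the integers $t$ according to the $l\ge0$ for which $2^{-l-1}t<t'\le2^{-l}t$. In the $l$-th group the margins are at least $2^l\epsilon$, and $t'$ at least doubles when we advance by two members. By Proposition~\ref{prop:count} with $N=3$, this group has $O(2^{-l}\epsilon^{-1}\log d)$ members. Now sum over $l$.
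\end{proof}

\subsection{Proof of Theorem A}

\begin{proof}[Proof of Theorem~A]
Suppose that $\xi$ is algebraic and not in $K$. Let $M$ be large and consider the indices $M\le n\le2M$.

In case (i), these repetitions satisfy~\eqref{eq:hyp} with $\alpha=\xi$. Group them according to the power of two $N$ with $N/2<\delta_n+3\le N$. There are $O(\log M)$ groups. In each of them the least margin $\epsilon_0$ satisfies $N^7/\epsilon_0\ll M^\gamma$. Proposition~\ref{prop:count} gives $M\ll M^\gamma(\log M)^3$, which is false.

In case (ii), the complement of the noise in $(s_n,t_n]$ has at least $(1-\vartheta)\epsilon_nt_n$ elements and consists of at most $1+\delta_n$ intervals. So $a_0\cdots a_{t_n}$ contains two occurrences of a word of length at least $(1-\vartheta)\epsilon_nt_n/(1+\delta_n)$. By~\eqref{eq:size}, Lemma~\ref{lem:pisot} applies with some $\epsilon$ such that $1/\epsilon=o(M)$. It gives $M=o(M)$, which is again false.
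\end{proof}

\begin{proof}[Proof of Corollary~A.1]
Take $K=\mathbb Q$ and $\beta=b$, and let $\cS$ consist of $\infty$ and the primes dividing $b$. Let $J$ be large and $Q=\lfloor c'J/\log d\rfloor$. Suppose that $p(n,\ba)\le Qn$ for all $n=2^j$ with $J\le j\le2J$. For each such $n$, put $t=(Q+1)n$. Some word of length $n$ then occurs twice in $a_0\cdots a_t$. Since $\h^*(t)=O(J)$, Lemma~\ref{lem:pisot} applies with $\epsilon=1/(Q+1)$. It gives $J\ll_b(Q+1)\log d$, which is false if $c'$ is small in terms of $b$. So for every large $J$, some $n\in[2^J,4^J]$ satisfies $p(n,\ba)>Qn\gg_bn\log n/\log d$.
\end{proof}

\section{Transcendence measure results}\label{s:meas}

\begin{proof}[Proof of Theorem~B]
Pass to a subsequence by taking, at each step, the first later repetition for which $t$ has at least doubled. Then $2\le t_{n+1}/t_n\le A$ for some $A$. After removing finitely many terms, the first condition in~\eqref{eq:hyp} holds for all $n$. These choices do not depend on $\alpha$ or $d$.

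Assume first that $\alpha\in K_\vv$. Let $n_0$ be the first index with $t_{n_0}\ge\h(\alpha)$, so that $t_{n_0}\ll1+\h(\alpha)$. By Proposition~\ref{prop:count}, the last condition in~\eqref{eq:hyp} fails for some $n$ with $n_0\le n\le n_0+O(\log2d)$. Hence
\[
-\log|\xi-\alpha|_\vv<t_n\log|\beta|_\vv\ll A^{O(\log2d)}(1+\h(\alpha)),
\]
which is the required bound.

If $\alpha\notin K_\vv$, let $\alpha'\ne\alpha$ be a conjugate of $\alpha$ over $K_\vv$. It is as close to $\xi$ as $\alpha$ is. By Liouville's inequality,
\[
2|\xi-\alpha|_\vv\ge|\alpha-\alpha'|_\vv\ge(2\HH(\alpha)^2)^{-d^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~B.1]
Assume that we are in neither of the first two cases. Then $\xi$ is transcendental by Theorem~B, and $\omega_{[K:\mathbb Q]}(\xi)$ is finite. Evaluating at $\xi$ the minimal polynomial of $\alpha\in K$, we get $|\xi-\alpha|_\vv\ge(2\HH(\alpha))^{-O(1)}$. So, for a larger $c$, the inequality of Theorem~B holds for all $\alpha$ of degree at most $d$.

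Let $P\in\mathbb Z[X]$ be non-zero, of degree at most $d$ and naive height $H$. Its roots have height at most $(d+1)H$, and its leading coefficient is at least $1/H$ at $\vv$. Factoring $P$ gives
\[
|P(\xi)|_\vv\ge H^{-1}\bigl(2(d+1)H\bigr)^{-d(2d)^c}.
\]
At an archimedean place, $|\cdot|_\vv$ is a fixed power of the usual modulus. The result follows after increasing $c$ once more.
\end{proof}

\section{Proof of Theorem C}\label{s:C}

We first write the noise as the value, at one large power of $1/\beta$, of a polynomial of small height. A similar change of variable is used in the study of sparse polynomials; see~\cite{FFK}.

\begin{proof}[Proof of Theorem~C]
Suppose that $\xi$ is algebraic of degree $d\ge2$ over $K$. We drop the index $n$, and all asymptotic notation refers to $n\to\infty$.

\smallskip\noindent\emph{Step 1: change of variable.}
Since $\delta=o(\log t)$, there are integers $J\to\infty$ with $J^{\delta+2}=t^{o(1)}$. Let $m_0=p$, and let $m_1,\dots,m_\delta$ be the left endpoints of the noise intervals. Apply Dirichlet's theorem to the numbers $Jm_j/t$. We find a positive multiple $L\le J^{\delta+2}$ of $J$ such that each $Lm_j/t$ is within $1/J$ of an integer. Put
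\[
u=\lfloor t/L\rfloor=t^{1-o(1)},\qquad\zeta=\beta^{-u}.
\]
Then $L\to\infty$, while $L$, $\ell$ and $\h^*(t)$ are $o(u)$. Hence $t=Lu+o(u)$. Moreover, $p$ and all points of the noise are within $o(u)$ of $\{0,u,\dots,Lu\}$.

Call a polynomial \emph{small} if its degree is $O(L)$ and the vector formed by $1$ and its coefficients has logarithmic height $o(u)$. Absorbing the factors $\beta^{o(u)}$ in the coefficients, we find small $U,V\in K[Z]$ with
\[
U(\zeta)=1-\beta^{-p},\qquad V(\zeta)=\sum_{s<i\le t}\tilde a_i\beta^{-i}.
\]
Here $U\ne0$ and $\deg U\le p/u+1=o(L)$. Put $G=\xi U-V$ and $W=\sum_{i\le s}\tilde a_i\beta^{-i}\in K$. By Lemma~\ref{lem:basic},
\begin{equation}\label{eq:W}
\h(W)=o(t),\qquad|G(\zeta)-W|_\vv\le|\zeta|_\vv^{L-o(1)}.
\end{equation}
By Liouville's inequality, the non-zero coefficients of a small polynomial over $K(\xi)$ have size $e^{o(u)}$ at $\vv$. Its lowest term therefore dominates at $\zeta$:
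\begin{equation}\label{eq:dom}
|f(\zeta)|_\vv=|\zeta|_\vv^{\ord_0f+o(1)}\ne0\qquad\text{for small non-zero }f\in K(\xi)[Z],
\end{equation}
where $\ord_0$ is the usual order of vanishing at $0$.

\smallskip\noindent\emph{Step 2: a curve through $(\zeta,W)$.}
Fix an integer $k>2d/\kappa$. By Lemma~\ref{lem:siegel}, there is a small non-zero $Q_k\in K[Z,X]$ with
\[
\deg_XQ_k\le k,\qquad\deg_ZQ_k\le2dL/k,\qquad Z^L\mid Q_k(Z,G(Z)).
\]
By~\eqref{eq:W}, $|Q_k(\zeta,W)|_\vv\le q^{-\kappa t+o(t)}$ and $\HH(Q_k(\zeta,W))\le q^{2dt/k+o(t)}$. So $Q_k(\zeta,W)=0$ for large $n$.

Fix one such integer $k_0$. Let $Q$ be a factor of $Q_{k_0}$ which is irreducible over $K$ and vanishes at $(\zeta,W)$, scaled to have a coefficient $1$. It is small by Gelfond's inequality~\cite[\S1.6]{BG}, because $L=o(u)$. By~\eqref{eq:dom}, $1\le\deg_XQ\le k_0$.

Every small $f\in K[Z,X]$ of bounded degree in $X$ which vanishes at $(\zeta,W)$ is divisible by $Q$. Indeed, $\Res_X(Q,f)$ is small and vanishes at $\zeta$, so it is zero by~\eqref{eq:dom}. We draw two consequences. Taking $f=Q_k$ for arbitrarily large fixed $k$, we get
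\[
\deg_ZQ=o(L).
\]
Next, $Q$ does not divide $\partial Q/\partial X$, so $(\zeta,W)$ is a smooth point of the curve $Q=0$. Being $K$-rational, it lies on every geometric component of this curve. Hence $Q$ is irreducible over $\Qbar$.

\smallskip\noindent\emph{Step 3: conjugation.}
From $Q(\zeta,W)=0$ and~\eqref{eq:W} we get $|Q(\zeta,G(\zeta))|_\vv\le|\zeta|_\vv^{L-o(1)}$. By~\eqref{eq:dom}, $Z^L$ divides $Q(Z,\xi U-V)$. As $Q,U,V$ are defined over $K$, the same holds for a conjugate $\xi'\ne\xi$ over $K$. Put
\[
Q'(Z,X)=Q\bigl(Z,X+(\xi'-\xi)U(Z)\bigr).
\]
Then $Z^L$ divides both $Q(Z,G)$ and $Q'(Z,G)$, and so it divides $\Res_X(Q,Q')$. This resultant has degree at most $2k_0(\deg_ZQ+k_0\deg U)=o(L)$, so it is zero. Both $Q$ and $Q'$ are irreducible over $\Qbar$, hence they are proportional.

The roots of $Q$ in an algebraic closure of $\Qbar(Z)$ thus form a non-empty finite set which is stable under translation by $(\xi'-\xi)U\ne0$. This is impossible in characteristic zero.
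\end{proof}

\end{document}
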